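\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[totalwidth=14cm,totalheight=20cm, hmarginratio=1:1]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\QH}{\mathcal{QH}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\dd}{\mathrm d}
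\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title[Failure of simultaneous uniformization]{Failure of simultaneous uniformization for quasi-Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bers' simultaneous uniformization theorem does not extend to quasi-Hitchin representations, whichever complex structure is put on the Hitchin component. For every adjoint complex simple Lie group of rank at least two and every closed surface of genus at least two, the quasi-Hitchin space is not biholomorphic to a product. The same holds for any larger domain of representations that are Anosov for a fixed parabolic subgroup. The obstruction lies in the boundary of quasi-Hitchin space, which we show contains open pieces of Levi-flat hypersurfaces.
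\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Several complex structures on Hitchin components are now known to be compatible with Goldman's symplectic form. In rank two, El Emam--Sagman \cite{ES2} and Collier--Toulisse--Wentworth \cite{CTW} obtained pseudo-K\"ahler metrics from the Labourie--Loftin complex structure. For $\SL(3,\R)$, Tamburelli \cite{Ta} identified this metric with the one built by symplectic reduction in \cite{RT1}, and Kim--Wan \cite{KW} then found uncountably many invariant K\"ahler metrics with the same two-form. In the case of Teichm\"uller space $\mathcal T$, the preferred complex structure can be read off the complex character variety: by a theorem of Bers \cite{Bers}, quasi-Fuchsian space is biholomorphic to $\mathcal T\times\overline{\mathcal T}$. It is natural to ask whether some complex structure on a Hitchin component $\Hit$ is singled out in the same way. The counterpart of quasi-Fuchsian space is the quasi-Hitchin space, the component of complex Borel Anosov representations containing $\Hit$.

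\medskip
\noindent Some partial versions of Bers' theorem are known. For $\SL(3,\C)$, El Emam--Sagman \cite{ES1} extended the Labourie--Loftin parameterization holomorphically to a large open subset of $\Hit\times\overline{\Hit}$, and Rungi--Tamburelli \cite{RT2} independently parameterized an open set of Anosov representations by an open subset of the same product. Dumas--Sanders \cite{DS} proved a local uniformization theorem. Farre--Pozzetti--Viaggi \cite{FPV} embedded the hyperconvex representations in a product of infinite-dimensional Teichm\"uller spaces. The Labourie--Loftin structure cannot give a global statement, because it contains entire curves while ratios of eigenvalues are bounded holomorphic functions on quasi-Hitchin space. This observation, however, says nothing about other complex structures.

\medskip
\noindent Here we show that no complex structure works, for any group of rank at least two. We first construct, for each non-separating simple closed curve and each simple root, an open piece of the boundary of quasi-Hitchin space on which the corresponding ratio of eigenvalues has modulus one. We then use the Schwarz lemma to show that, on a product, each of these ratios would depend on one factor only. The relations among eigenvalues of simple closed curves rule this out.

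\subsection{Statement and conventions}

Throughout, $\Gamma$ is the fundamental group of a closed oriented surface $\Sigma$ of genus at least two, $G$ is a complex simple Lie group of adjoint type, and $\mathfrak X$ is the variety of characters of $\Gamma$ in $G$. We fix a maximal torus with Lie algebra $\mathfrak h$, simple roots $\alpha_j$, fundamental weights $\omega_j$ and Chevalley generators $E_j,F_j$. Put $E=\sum_jE_j$. The principal homomorphism $\iota:\PGL(2,\C)\to G$ is normalized to send $z\mapsto z+t$ to $\exp(tE)$ and diagonal matrices to the torus.

The group $G$ acts projectively on the irreducible module $V_j$ of highest weight $\omega_j$. We give $V_j$ a Hermitian product invariant under the standard compact form. For $B$ acting on $V_j$, let
\[
\theta_j(B)=\norm{\wedge^2B}/\norm{B}^2
\]
be the ratio of its second singular value to its first. By \cite{KLP,BPS}, a representation $\rho$ is \emph{$P_j$-Anosov} if and only if there are $C,c>0$ such that
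\[
\theta_j(\rho(w))\le Ce^{-c|w|}\qquad\text{for all }w\in\Gamma,
\]
where $|w|$ is the word length. It is \emph{Borel Anosov} if this holds for every $j$. Being Anosov for a given proper parabolic subgroup implies being $P_j$-Anosov for some $j$. These conditions define open subsets of $\mathfrak X$ \cite{GGKW}.

An element of $G$ is \emph{loxodromic} if it is conjugate to an element $\lambda$ of the torus with $|\lambda^{\alpha_j}|>1$ for all $j$. If $\rho$ is Borel Anosov and $\gamma\neq1$, then $\rho(\gamma)$ is loxodromic, and we set
\[
\mu_{\gamma,j}(\rho)=\lambda^{-\alpha_j}.
\]
These functions are holomorphic and take values in the punctured unit disc. For $G=\PGL(n,\C)$ they are the ratios of consecutive eigenvalues.

The \emph{Fuchsian locus} consists of the compositions of Fuchsian representations with $\iota$. The \emph{quasi-Hitchin space} $\QH\subset\mathfrak X$ is the connected component of Borel Anosov characters containing this locus. It contains the Hitchin component $\Hit$ of the split real form \cite{La,FG}.

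\begin{theorem}\label{thm:main}
Suppose that $G$ has rank at least two. Let $\Omega\subset\mathfrak X$ be a connected open set which contains $\QH$ and consists of $P_i$-Anosov characters, for some fixed $i$. If $\Omega$ is biholomorphic to a product of two complex spaces, then one of them is a point. In particular, there is no complex structure on $\Hit$ for which $\QH$ is biholomorphic to $\Hit\times\overline{\Hit}$.
\end{theorem}

No equivariance under the mapping class group is assumed. The theorem follows from an infinitesimal statement. A representation is \emph{good} if its image lies in no proper parabolic subgroup and is centralized only by the center. Good characters form a smooth Zariski open subset of $\mathfrak X$, which contains the Fuchsian locus. Let $\QH^\circ$ be the connected component of good points of $\QH$ containing that locus. We write $\norm{v}_\Omega$ for the Kobayashi--Royden norm of a tangent vector to $\Omega$.

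\begin{theorem}\label{thm:schur}
Let $G$ and $\Omega$ be as in Theorem~\ref{thm:main}. Let $S$ be a holomorphic endomorphism of $T\QH^\circ$ such that $\norm{Sv}_\Omega\le C\norm{v}_\Omega$ for some constant $C$ and all $v$. Then $S$ is scalar at every point. Consequently, no almost complex structure on $\Hit$ has a bounded holomorphic extension to $\QH^\circ$.
\end{theorem}

In contrast, the complex structure of $\mathcal T$ extends to quasi-Fuchsian space as a holomorphic endomorphism preserving the Kobayashi--Royden norm. The difference comes from the following description of part of the boundary of $\QH$.

\begin{theorem}\label{thm:faces}
Suppose that $G$ has rank at least two. Let $\gamma$ be a non-separating simple closed curve and let $\alpha_i$ be a simple root. There is a holomorphic chart $(z,w)\in\mathbb D\times\mathbb B$ of $\mathfrak X$, where $\mathbb D$ is a small disc centered on the unit circle and $\mathbb B$ is a ball, with the following properties.
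\begin{enumerate}[(i)]
\item The set $\{|z|<1\}$ lies in $\QH^\circ$. On it, $\mu_{\gamma,i}=z$, and $|\mu_{\gamma,j}|\le c$ for $j\neq i$, where $c<1$ is a constant.
\item No point of the hypersurface $\{|z|=1\}$ is $P_i$-Anosov.
\end{enumerate}
\end{theorem}

In $\PGL(2,\C)$, a ratio of modulus one produces an elliptic or parabolic element, and no such chart exists. In higher rank, we find small perturbations of a regular unipotent element which have two eigenvalues of equal modulus, but whose high powers all still behave like high powers of the unipotent. We use them as holonomies of $\gamma$ when opening the node of a noded Fuchsian representation.

\section{The Anosov property near a noded surface}

In this section we give a sufficient condition for a representation to be Borel Anosov. It is in the spirit of McMullen's criteria for strong convergence \cite{Mc} and of Weisman's peripheral stability \cite{We}. The proof combines continued fractions with a standard invariant cone argument.

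Let $v_j$ and $v_j^-$ be unit vectors of highest and lowest weight in $V_j$. Put
\[
\Delta_j(B)=\ip{Bv_j^-}{v_j},\qquad \Pi_j=\ip{\,\cdot\,}{v_j^-}v_j .
\]
For $g\in G$, define
\[
d(g)=\max_j\norm{\frac{g}{\Delta_j(g)}-\Pi_j}_{\mathrm{HS}}\in[0,\infty],
\]
where $g$ acts on $V_j$ through any lift and the norm is the Hilbert--Schmidt norm. Finally, let $D_s=\iota(z\mapsto z/s)$, so that $\Ad(D_s)E_j=E_j/s$.

\begin{lemma}\label{lem:d}
The function $d$ has the following properties.
\begin{enumerate}[(i)]
\item $d(g^{-1})=d(g)$.
\item $d(D_sgD_s^{-1})\le|s|\,d(g)$ for $s\in\C$ with $0<|s|\le1$.
\item Given $K,\varepsilon>0$, there is a neighborhood of the identity such that, for $g_1,g_2$ in it, $d(g_1gg_2)\le d(g)+\varepsilon$ whenever $d(g)\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The dual of a fundamental module is fundamental, and $g$ acts on it by the inverse transpose. This gives (i). Conjugation by $D_s$ multiplies a matrix entry that raises the height of the weight by $m$ by the factor $s^{-m}$. The entry $\Delta_j$ is the only one for which $m$ is maximal, which gives (ii). Property (iii) is uniform continuity near the compact subset of $\prod_j\mathbb P(\End V_j)$ defined by $d\le K$.
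\end{proof}

Under the principal $\SL(2,\C)$, the module $V_j$ is a sum of modules $\mathrm{Sym}^m\C^2$ with all $m$ of the same parity. The largest value $m=m_j$ occurs once, and that summand contains $v_j$ and $v_j^-$. In particular $\Delta_j(\exp E)\neq0$. The formula
\[
\bar\iota(M)=\bigoplus\det(M)^{(m_j-m)/2}\,\mathrm{Sym}^m(M)
\]
extends the projective action of $\PGL(2,\C)$ to a continuous multiplicative map $\End\C^2\to\End V_j$, which sends matrices of rank one to matrices of rank one. Set
\[
U=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
A_k=U^kJ=\begin{pmatrix}k&1\\1&0\end{pmatrix},\quad
A_\infty=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
\]
The set $\mathcal A=\{A_1,A_2,\dots,A_\infty\}$ is compact in $\mathbb P(\End\C^2)$, and $\bar\iota(A_\infty)$ is proportional to $\Pi_j\,\iota(J)$.

\begin{lemma}\label{lem:cone}
There are a neighborhood $\mathcal U_j$ of $\bar\iota(\mathcal A)$ in $\mathbb P(\End V_j)$ and constants $C,c>0$ such that, for all invertible $B_1,\dots,B_m\in\mathcal U_j$,
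\[
\theta_j(B_1\cdots B_m)\le Ce^{-cm}
\qquad\text{and}\qquad
\theta_j(B_1\cdots B_m)\le C^m\prod_{k=1}^m\theta_j(B_k).
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of matrices $\left(\begin{smallmatrix}1&x\\y&xy\end{smallmatrix}\right)$ with $x,y\in[0,1]$. A product of $L$ matrices $A_k$, with $k$ finite, has non-negative entries and determinant $\pm1$. Its upper left entry is its largest one, and is at least the $L$-th Fibonacci number. Hence products of $L$ elements of $\mathcal A$, which are never zero, approach $\mathcal R$ projectively and uniformly as $L\to\infty$.

The product of two elements of $\mathcal R$ is non-zero. So the images of the rank one maps in $\bar\iota(\mathcal R)$ have a compact neighborhood $O\subset\mathbb P(V_j)$ which misses all their kernels. There is therefore $\kappa\in(0,1)$ such that every $M$ of norm one close enough to $\bar\iota(\mathcal R)$ satisfies
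\begin{equation}\label{eq:block}
M(O)\subset O,\qquad \norm{Mv}\ge\kappa\norm v\ \text{ for }[v]\in O,\qquad \norm{\wedge^2M}\le\kappa^2/2 .
\end{equation}
Choose $L$ large, and then $\mathcal U_j$ small, so that every product of between $L$ and $2L$ elements of $\mathcal U_j$ satisfies \eqref{eq:block} after normalization. We may also assume that every product of at most $2L$ elements of $\mathcal U_j$ of norm one has norm at least $\kappa'$, for some $\kappa'\in(0,1)$.

Normalize the $B_k$ to have norm one. If $m\ge L$, cut the product into $p\ge m/2L$ blocks of length between $L$ and $2L$. Then \eqref{eq:block} gives $\theta_j(B_1\cdots B_m)\le2^{-p}$, which is the first inequality. For every $m$ we also get $\norm{B_1\cdots B_m}\ge(\kappa\kappa')^m$. The second inequality follows because $\norm{\wedge^2\,\cdot\,}$ is submultiplicative.
\end{proof}

\noindent Now fix a non-separating simple closed curve $\gamma$ and let $\Gamma'=\pi_1(\Sigma\setminus\gamma)$. This group is free on generators $x_k,y_k,c_+$, with at least one pair $x_k,y_k$, and
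\[
\Gamma=\langle\Gamma',\eta\mid\eta c_+\eta^{-1}=c_-\rangle,
\qquad c_-=\prod_k[x_k,y_k]\;c_+ ,
\]
where $c_+$ represents $\gamma$. Gluing ideal triangles without shear gives $\Sigma\setminus\gamma$ a hyperbolic structure with two cusps. It identifies $\Gamma'$ with a subgroup of finite index of $\Lambda=\PGL(2,\Z)$. Choose $u_\pm\in\Lambda$ with $u_\pm^{-1}c_\pm u_\pm=U^{n_\pm}$. Put $p_\pm=u_\pm\diag(n_\pm,1)$, so that $p_\pm^{-1}c_\pm p_\pm=U$. For a representation $\rho:\Gamma\to G$ we write
\[
C_\pm=\iota(p_\pm)^{-1}\rho(c_\pm)\iota(p_\pm),\qquad
H=\iota(p_-)^{-1}\rho(\eta)\iota(p_+).
\]
The relation of $\Gamma$ becomes $HC_+H^{-1}=C_-$.

\begin{proposition}\label{prop:criterion}
For every $K>0$ there is $\varepsilon>0$ such that $\rho$ is Borel Anosov whenever the following conditions hold:
\begin{enumerate}[(a)]
\item $\rho$ is $\varepsilon$-close to $\iota$ on the generators of $\Gamma'$;
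\item $d(C_\pm^k)\le\varepsilon+K/|k|$ for all integers $k\neq0$;
\item $d(HC_+^k)\le\varepsilon$ for all integers $k$;
\item $C_+$ is loxodromic.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a set of representatives of $\Gamma'\backslash\Lambda$. Define $\phi:\Lambda\to G$ by $\phi(gu)=\rho(g)\iota(u)$, for $g\in\Gamma'$ and $u$ a representative. Then $\phi$ is $\rho$-equivariant, and it tends to $\iota$ pointwise as $\varepsilon\to0$. Let $\Lambda_\infty\subset\Lambda$ be the stabilizer of $\infty$.

\smallskip
\noindent\emph{Step 1: the letters.}
We call \emph{letters} the elements of the two forms
\[
\phi(u)^{-1}\phi(uA_k)
\qquad\text{and}\qquad
\phi(u_{-\nu}Q)^{-1}\rho(\eta)^{\nu}\phi(u_\nu PJ),
\]
where $u\in\Lambda$, $k\ge1$, $\nu=\pm1$ and $P,Q\in\Lambda_\infty$. We claim that, for small $\varepsilon$, every letter lies in every $\mathcal U_j$.

We have $\Lambda=\Gamma'u_+\Lambda_\infty\cup\Gamma'u_-\Lambda_\infty$. Moreover $u_\pm U^{n_\pm}=c_\pm u_\pm$, and $U^{n_\pm}$ generates a subgroup of finite index of $\Lambda_\infty$. By equivariance, each letter can therefore be written as
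\begin{equation}\label{eq:letter}
\bigl[\phi(u_{\nu'}Q)^{-1}\iota(p_{\nu'})\bigr]\;Y\;
\bigl[\iota(p_\nu)^{-1}\phi(u_\nu PJ)\bigr],
\end{equation}
with $P,Q$ in a fixed finite subset of $\Lambda_\infty$. For a letter of the first kind, $\nu'=\nu$ and $Y=C_\nu^l$, where $k=|n_\nu l|+O(1)$. For a letter of the second kind, $\nu'=-\nu$ and $Y=H^\nu C_\nu^l$. We call $l\in\Z$ the exponent of the letter.

As $\varepsilon\to0$, the two brackets tend to $b_1$ and $b_2\iota(J)$, where $b_1,b_2$ range over a finite subset of the positive Borel subgroup. Note that $b_1\Pi_jb_2$ is proportional to $\Pi_j$. Hence there is $\varepsilon_0>0$ such that \eqref{eq:letter} is close to $\bar\iota(A_\infty)$, and lies in $\mathcal U_j$, whenever $\varepsilon\le\varepsilon_0$ and $d(Y)\le2\varepsilon_0$. By (c) and the identity $H^{-1}C_-^l=(HC_+^{-l})^{-1}$, this covers all letters of the second kind. By (b), it covers those of the first kind with $|l|\ge K/\varepsilon_0$. Finitely many letters remain, and each tends to some $\iota(A_k)$ as $\varepsilon\to0$. This proves the claim.

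\smallskip
\noindent\emph{Step 2: spelling an element of $\Gamma$.}
After multiplication on each side by $\eta^{\pm1}$, any element of $\Gamma$ has a reduced expression
\[
w=\eta^{\nu_0}g_1\eta^{\nu_1}\cdots g_q\eta^{\nu_q},\qquad g_r\in\Gamma'.
\]
It suffices to treat such elements. Being reduced means exactly that no element $u_{\nu_{r-1}}^{-1}g_ru_{-\nu_r}$ fixes $\infty$. Expanding the image of $\infty$ as a continued fraction, we find $P_r,Q_r\in\Lambda_\infty$ and a possibly empty list of positive integers $k_1,\dots,k_p$ with
\[
g_ru_{-\nu_r}Q_r=u_{\nu_{r-1}}P_rJA_{k_1}\cdots A_{k_p}.
\]
Thus $\phi(u_{\nu_{r-1}}P_rJ)^{-1}\rho(g_r)\phi(u_{-\nu_r}Q_r)$ telescopes into $p$ letters of the first kind. Put $Q_0=P_{q+1}=1$, and alternate these products with the letters
\[
\phi(u_{-\nu_r}Q_r)^{-1}\rho(\eta)^{\nu_r}\phi(u_{\nu_r}P_{r+1}J),\qquad 0\le r\le q.
\]
We obtain
\[
\phi(u_{-\nu_0})^{-1}\rho(w)\,\phi(u_{\nu_q}J)=B_1\cdots B_m,
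\]
where the $B_k$ are letters, with exponents $l_k$.

The same computation is valid in $\Gamma$, with $\rho$ replaced by the identity and $\phi$ by the map $gu\mapsto g$. There a letter of exponent $l$ has word length $O(1+|l|)$. Hence $|w|=O(m+\sum_k|l_k|)$.

\smallskip
\noindent\emph{Step 3: the singular value gaps.}
By (d) and \eqref{eq:letter}, we have $\theta_j(B_k)\le C'e^{-c'|l_k|}$, with positive constants depending on $\rho$. Lemma~\ref{lem:cone} then bounds $-\log\theta_j(B_1\cdots B_m)$ from below by both
\[
cm-\log C\qquad\text{and}\qquad c'\sum_k|l_k|-m\log(CC').
\]
A convex combination with small weight on the second expression is at least $c''(m+\sum_k|l_k|)-C''$, with $c''>0$. By Step 2, $\theta_j(\rho(w))$ decays exponentially in $|w|$.
\end{proof}

\section{The tau functions near a wall}

From now on $G$ has rank at least two. We will take $C_\pm=\exp X(sa)$, where $s>0$ is small and
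\[
X(a)=E+a,\qquad a\in\mathfrak h.
\]
The powers of this element are governed by the functions
\[
\tau_j(t,a)=\Delta_j\bigl(\exp tX(a)\bigr),
\]
which are tau functions of Kostant's Toda lattice \cite{Ko79}. We have
\begin{equation}\label{eq:scaling}
X(ta)=t\Ad(D_t)X(a),\qquad \tau_j(t,a)=t^{m_j}\Delta_j\bigl(\exp X(ta)\bigr).
\end{equation}
In particular $t^{-m_j}\tau_j(t,a)$ is entire and does not vanish at $t=0$.

We need one fact from total positivity. With a suitable choice of the phase of $v_j^-$, the generalized minor $\Delta_j(\exp(t_1E_{l_1})\cdots\exp(t_pE_{l_p}))$ is a polynomial with non-negative coefficients, for every sequence $l_1,\dots,l_p$ \cite[Theorem 5.8]{BZ}. Taking the coefficient of $t_1\cdots t_p$ gives
\begin{equation}\label{eq:positivity}
\Delta_j(E_{l_1}\cdots E_{l_p})\ge0 .
\end{equation}
We call $a\in\mathfrak h$ real if all $\alpha_j(a)$ are real.

\begin{lemma}\label{lem:real}
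Let $a$ be real and put $\varphi_j(t)=e^{-t\omega_j(a)}\tau_j(t,a)$. Then $\varphi_j$ is positive and non-decreasing for $t>0$. If $\alpha_j(a)=0$, then $\varphi_j$ is also convex for $t\ge0$, and $\varphi_j(0)=\varphi_j'(0)=0$.
\end{lemma}

\begin{proof}
For a sequence $\mathbf l=(l_1,\dots,l_p)$, set
\[
n_{\mathbf l}(t)=e^{-t(\omega_j-\alpha_{l_1}-\dots-\alpha_{l_p})(a)}\,
\Delta_j\bigl(E_{l_1}\cdots E_{l_p}\exp tX(a)\bigr).
\]
Differentiation gives $n_{\mathbf l}'=\sum_le^{-t\alpha_l(a)}n_{(\mathbf l,l)}$. Moreover $n_{\mathbf l}(0)\ge0$ by \eqref{eq:positivity}, and $n_{\mathbf l}=0$ when $p>m_j$. By descending induction on $p$, every $n_{\mathbf l}$ is non-negative and non-decreasing for $t\ge0$. The function $\varphi_j=n_\emptyset$ is non-zero for small $t>0$ by \eqref{eq:scaling}, so it is positive for all $t>0$.

For $l\neq j$ we have $n_{(l)}=0$, because $\omega_j-\alpha_l$ is not a weight of $V_j$. If $\alpha_j(a)=0$, it follows that $\varphi_j'=n_{(j)}$, which is non-decreasing. Since the rank is at least two, $\dim V_j>2$. So neither $\omega_j$ nor $\omega_j-\alpha_j$ is the lowest weight, and $n_\emptyset(0)=n_{(j)}(0)=0$.
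\end{proof}

We say that a bounded set $Z\subset\mathfrak h$ is \emph{tame} if there are $K>0$ and $y\in(0,1]$ such that
\begin{equation}\label{eq:tame}
d\bigl(\exp\zeta X(sa)\bigr)\le K\max(s,|\zeta|^{-1})
\end{equation}
for all $a\in Z$, $s\in(0,1]$ and $\zeta\in\C$ with $|\zeta|\ge1$ and $|\Imm\zeta|\le y/s$. A finite union of tame sets is tame.

\begin{lemma}\label{lem:tame}
Let $a'\in Z\subset\mathfrak h$. Suppose that $\tau_j(t,a')\neq0$ for all $j$ and all $t>0$. Suppose also that there are $K,T,y>0$ such that, on each $V_j$,
\begin{equation}\label{eq:infinity}
\norm{\exp tX(a)}\le K|\tau_j(t,a)|
\qquad\text{for }\Ree t\ge T,\ |\Imm t|\le y
\end{equation}
and all $a\in Z$ near $a'$. Then some neighborhood of $a'$ in $Z$ is tame.
\end{lemma}

\begin{proof}
Consider $d(\exp X(ta))$ for $|t|\le1$, and $d(\exp tX(a))$ for $|t|\ge1$. Both are finite when $a=a'$ and $t$ is real, by the first hypothesis, \eqref{eq:scaling} and Lemma~\ref{lem:d}(i). After decreasing $y$, both are bounded for $|\Imm t|\le y$ and $a\in Z$ near $a'$. Indeed, this follows from compactness when $|\Ree t|$ is bounded, and from \eqref{eq:infinity} and Lemma~\ref{lem:d}(i) when it is large.

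With $t=s\zeta$, Equation \eqref{eq:scaling} gives
\[
\exp\zeta X(sa)=D_{1/\zeta}\exp\bigl(X(ta)\bigr)D_{1/\zeta}^{-1}
=D_s\exp\bigl(tX(a)\bigr)D_s^{-1}.
\]
Apply Lemma~\ref{lem:d}(ii) to the first expression if $|t|\le1$, and to the second otherwise.
\end{proof}

Let $a^0\in\mathfrak h$ be defined by $\alpha_j(a^0)=1$ for all $j$. It lies in the principal $\mathfrak{sl}(2,\C)$.

\begin{proposition}\label{prop:path}
For every $i$ there are a path in $\mathfrak h$ from $a^0$ to a point $a^*$, and a neighborhood $N$ of $a^*$, with the following properties.
\begin{enumerate}[(i)]
\item All simple roots have positive real part along the path, except that $\alpha_i(a^*)$ is purely imaginary and non-zero.
\item The union of the path with $N\cap\{\Ree\alpha_i\ge0\}$ is tame.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $X(a)$ is triangular on $V_j$, and its eigenvalues are the weights evaluated at $a$.

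\smallskip
\noindent\emph{Step 1: one dominant eigenvalue.}
Let $a'$ be real, with $\alpha_l(a')\ge0$ for all $l$ and $\alpha_j(a')>0$. Then $\omega_j(a')$ is a simple eigenvalue on $V_j$, larger than all the others. So $e^{-t\omega_j(a)}\exp tX(a)$ converges to a spectral projection as $\Ree t\to+\infty$, uniformly for $a$ near $a'$ and $|\Imm t|\le1$. By Lemma~\ref{lem:real}, $\Delta_j$ is positive on this projection when $a=a'$. Hence \eqref{eq:infinity} holds on $V_j$ near $a'$. In particular, every point of the open real Weyl chamber has a tame neighborhood in $\mathfrak h$.

\smallskip
\noindent\emph{Step 2: two dominant eigenvalues.}
Fix a real $b$ with $\alpha_i(b)=0$ and $\alpha_j(b)>0$ for $j\neq i$. Let $a$ vary in a small neighborhood $W\subset\mathfrak h$ of $b$, and write $x=\alpha_i(a)$. Step 1 applies to $V_j$ for $j\neq i$. On $V_i$ we have
\[
X(a)v_i=\omega_i(a)v_i,\qquad X(a)F_iv_i=(\omega_i(a)-x)F_iv_i+v_i .
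\]
The real parts of all other eigenvalues are smaller by a definite amount. The spectral projection onto the span of $v_i$ and $F_iv_i$ sends $v_i^-$ to $c_0(a)v_i+c_1(a)F_iv_i$, with $c_0,c_1$ holomorphic. Therefore, for some $\kappa>0$,
\[
e^{-t\omega_i(a)}\tau_i(t,a)=c_0(a)+c_1(a)\frac{1-e^{-tx}}{x}+O(e^{-\kappa\Ree t}),
\]
uniformly for $a\in W$, $\Ree t\ge0$ and $|\Imm t|\le1$.

At $a=b$ this reads $\varphi_i(t)=c_0+c_1t+o(1)$. By Lemma~\ref{lem:real}, $\varphi_i'$ increases from $0$ to $c_1(b)$ and is not identically zero. Hence
\[
c_1(b)>0,\qquad c_0(b)=\int_0^\infty\bigl(\varphi_i'(t)-c_1(b)\bigr)\,\dd t<0 .
\]
The function $q=-c_0/c_1$ is thus holomorphic near $b$, and $q(b)>0$. Equation \eqref{eq:scaling} gives $q(sa)=q(a)/s$ for complex $s$ near $1$. We rewrite the expansion as
\begin{equation}\label{eq:M}
\frac{e^{-t\omega_i(a)}\tau_i(t,a)}{c_1(a)}=M+R,
\qquad
M=\frac{1-xq-e^{-tx}}{x},\quad R=O(e^{-\kappa\Ree t}).
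\end{equation}

\smallskip
\noindent\emph{Step 3: choice of the path.}
Let $Q$ be a bound for $|q|$ on $W$. Choose $T\ge4Q+4$ so that, for $t\ge T$ and $a\in W$, we have $|R|\le1/2$ and $\tau_j(t,a)\neq0$ for $j\neq i$. By \eqref{eq:scaling} and Lemma~\ref{lem:real}, we can then shrink $W$ so that no $\tau_j$ vanishes on $(0,T]\times W$. We take $W$ convex.

Let $b'=e^{-\ii\vartheta}b\in W$, with $\vartheta>0$ small. Then $\alpha_i(b')=0$ and $\Imm q(b')>0$. Fix $\beta\in(0,1)$ smaller than $\Imm q(b')$. Let $h\in\mathfrak h$ satisfy $\alpha_i(h)=1$ and $\alpha_j(h)=0$ for $j\neq i$. For a small $r>0$, our path consists of three pieces:
\begin{itemize}
\item the real segment from $a^0$ to $b+rh$;
\item the segment from $b+rh$ to $b'+rh$;
\item the arc $b'+re^{\ii\psi}h$, for $0\le\psi\le\pi/2$.
\end{itemize}
We take $r\le1/T$ so small that the last two pieces lie in $W$, that $\Imm q\ge\beta$ on the arc, and that $|R|<\beta$ for $t\ge1/r$. Property (i) holds by construction, and the first piece is tame by Step 1.

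\smallskip
\noindent\emph{Step 4: there are no positive zeros.}
On the last two pieces $x=re^{\ii\psi}$, and either $\psi=0$ or $\Imm q\ge\beta$. We must show that $\tau_i(t,a)\neq0$ for $t\ge T$.

Suppose first that $T\le t\le1/r$. Since $|1-e^{-\zeta}|\ge|\zeta|/4$ for $|\zeta|\le1$, we get $|M|\ge t/4-Q\ge1>|R|$.

Suppose next that $t\ge1/r$. Then $|e^{-tx}|\le e^{-\cos\psi}\le1-\frac12\cos\psi$, so
\begin{align*}
|M|&\ge\frac{1-\Ree(xq)-|e^{-tx}|}{r}\\
&\ge\Bigl(\frac1{2r}-Q\Bigr)\cos\psi+\sin\psi\,\Imm q\\
&\ge\beta(\cos\psi+\sin\psi)\ge\beta>|R|.
\end{align*}

\smallskip
\noindent\emph{Step 5: the bound at infinity.}
Let $a'$ be a point on one of the last two pieces, and let $a$ be near $a'$ with $\Ree x\ge0$. Since $x$ stays away from zero, $e^{-t\omega_i(a)}\exp tX(a)$ is uniformly bounded on $V_i$ for $\Ree t\ge0$ and $|\Imm t|\le1$. To obtain \eqref{eq:infinity}, it is therefore enough to bound $|M|$ from below for large $\Ree t$.

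If $a'\neq a^*$, then $e^{-tx}\to0$ uniformly, while $|1-xq|\ge1/2$. If $a'=a^*$, then $|1-xq|\ge1+r\beta/2$ for $a$ near $a^*$, while $|e^{-tx}|\le e^{2ry}<1+r\beta/4$ for $|\Imm t|\le y$ and $y$ small. In both cases \eqref{eq:infinity} holds. Lemma~\ref{lem:tame} and the compactness of the path give (ii).
\end{proof}

\begin{remark}
For $G=\PGL(3,\C)$ and $a=\diag(a_1,a_2,a_3)$, we have
\[
\tau_1(t,a)=\sum_{k=1}^3\frac{e^{ta_k}}{\prod_{l\neq k}(a_k-a_l)} .
\]
For $i=1$, the point $a^*$ satisfies $\Ree a_1=\Ree a_2$ and $|a_1-a_3|<|a_2-a_3|$. The first term then dominates the second through its coefficient, although the two exponentials have the same modulus. In rank one the two coefficients are opposite, and this cannot happen.
\end{remark}

\section{The flat pieces of the boundary}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
Let $Z$ be the tame set of Proposition~\ref{prop:path}, with constants $K$ and $y$. Let $\varepsilon$ be given by Proposition~\ref{prop:criterion} for this $K$.

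\smallskip
\noindent\emph{Step 1: opening the node.}
The elements $x_1,y_1$ generate a Zariski dense subgroup of $\PGL(2,\C)$. The image of $\iota$ has trivial centralizer and lies in no proper parabolic subgroup \cite{Ko59}. Hence $\iota|_{\Gamma'}$ is good. The product of commutators is a submersion at any tuple with discrete centralizer \cite{Go84}, so
\[
(C_+,C_-):\operatorname{Hom}(\Gamma',G)\longrightarrow G\times G
\]
is a submersion at $\iota|_{\Gamma'}$. Choose a neighborhood $\mathcal O$ of $\iota|_{\Gamma'}$, made of good representations satisfying (a), on which this map is a trivial fibration with connected fibers.

For small $s>0$ and $a\in Z\cup N$, let $\mathcal F(a)$ be the set of representations of $\Gamma$ with
\[
\rho|_{\Gamma'}\in\mathcal O,\qquad C_+=C_-=\exp X(sa),\qquad H=H(a):=\exp\Bigl(\frac{\ii\,y}{s}X(sa)\Bigr).
\]
These sets are non-empty and connected, and they form a trivial family in $a$. Take $s\le y$ with $Ks/y\le\varepsilon/2$. For $a\in Z$, we apply \eqref{eq:tame} with $\zeta=k$ and with $\zeta=k+\ii\,y/s$. This gives (b) and (c), with $\varepsilon/2$ in place of $\varepsilon$. If all $\Ree\alpha_j(a)$ are positive, (d) also holds. Thus $\mathcal F(a)$ consists of good Borel Anosov representations for every $a\neq a^*$ on the path.

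\smallskip
\noindent\emph{Step 2: identification of the component.}
The submersion property also holds for the group $\PGL(2,\C)$, and $X(sa^0)$ lies in the principal subalgebra. So, for small $s$, the set $\mathcal F(a^0)$ contains a representation $\iota\circ\rho_1$, with $\rho_1:\Gamma\to\PGL(2,\C)$. Since $\iota\circ\rho_1$ is Anosov, $\rho_1$ is convex cocompact, hence quasi-Fuchsian. Quasi-Fuchsian space is connected, and $\iota$ maps it to good Borel Anosov characters. Therefore $\mathcal F(a)$ projects into $\QH^\circ$ for every $a\neq a^*$ on the path.

\smallskip
\noindent\emph{Step 3: a neighborhood of the endpoint.}
No root vanishes at $a^*$. So we may fix $s$ small enough that, in addition, $\exp X(sa^*)$ is regular semisimple. Choose $\rho^*\in\mathcal F(a^*)$. For every representation $\rho$ close to $\rho^*$, we can write
\[
C_+=g\exp\bigl(X(sa)\bigr)g^{-1},
\]
with $g$ close to the identity and $a\in N$ depending holomorphically on the character of $\rho$. The element $g'=HgH(a)^{-1}$ is also close to the identity, and
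\[
C_-=g'\exp\bigl(X(sa)\bigr)g'^{-1},\qquad
HC_+^k=g'H(a)\exp\bigl(kX(sa)\bigr)g^{-1}.
\]
Suppose that $\Ree\alpha_i(a)>0$. Then $a\in Z$, and Lemma~\ref{lem:d}(iii) shows that $\rho$ satisfies (b) and (c). Conditions (a) and (d) are clear. So $\rho$ is Borel Anosov, with $\mu_{\gamma,j}=e^{-s\alpha_j(a)}$.

Set $z=e^{-s\alpha_i(a)}$. The families $\mathcal F(a)$ show that $\dd z\neq0$ at $[\rho^*]$, so $z$ can be completed to a small chart $\mathbb D\times\mathbb B$ of good characters. The set $\{|z|<1\}$ is connected and consists of Borel Anosov characters. It meets $\QH^\circ$ by Step 2, so it is contained in $\QH^\circ$. The bound on $\mu_{\gamma,j}$ for $j\neq i$ follows from $\Ree\alpha_j(a^*)>0$. This proves (i). If $|z|=1$, then $\rho(\gamma)$ has two eigenvalues of maximal modulus on $V_i$, which proves (ii).
\end{proof}

\section{The eigenvalues of simple closed curves}

We need two facts about the functions $\mu_{\gamma,j}$. Let $\widetilde G$ be the simply connected cover of $G$. Representations in $\QH^\circ$ lift to $\widetilde G$, because the Fuchsian ones do.

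Let $\gamma,\delta\in\Gamma$ be represented by simple loops which meet only at the base point, where they cross. Then $\gamma^m\delta$ represents a non-separating simple closed curve for every $m$. Expansions along such families of curves were used by Bridgeman--Canary--Labourie \cite{BCL} to prove simple length rigidity. Write $\alpha_j=\sum_lN_{jl}\omega_l$, so that $(N_{jl})$ is the Cartan matrix.

\begin{lemma}\label{lem:expansion}
There are holomorphic $1$-forms $\xi_j$ and holomorphic functions $b_l\not\equiv0$ on $\QH^\circ$ such that, as $m\to+\infty$,
\begin{equation}\label{eq:expansion}
\dd\log\mu_{\gamma^m\delta,j}
=m\,\dd\log\mu_{\gamma,j}+\xi_j-\sum_lN_{jl}\,\dd\bigl(b_l\mu_{\gamma,l}^m\bigr)+O(r^{2m})
\end{equation}
at every point where $\max_l|\mu_{\gamma,l}|<r<1$.
\end{lemma}

\begin{proof}
Locally, choose a holomorphic family of lifts to $\widetilde G$ in which $\rho(\gamma)=\lambda$ lies in the torus, with $|\lambda^{\alpha_j}|>1$ for all $j$. Take a basis of weight vectors of $V_l$ beginning with $v_l,F_lv_l$. In this basis,
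\[
\rho(\gamma)=\lambda^{\omega_l}\diag(1,\mu_{\gamma,l},\dots),
\]
and the omitted entries have modulus less than $r^2$. Let $M$ be the matrix of $\rho(\delta)$. The element $\delta$ does not send the attracting fixed point of $\gamma$ in $\partial\Gamma$ to the repelling one. By transversality of the Anosov boundary map, $M_{11}\neq0$.

First order perturbation of a simple eigenvalue shows that the top eigenvalue of $\rho(\gamma^m\delta)$ on $V_l$ is
\[
\lambda^{m\omega_l}M_{11}\bigl(1+b_l\mu_{\gamma,l}^m+O(r^{2m})\bigr),
\qquad b_l=\frac{M_{12}M_{21}}{M_{11}^2},
\]
locally uniformly. Neither $b_l$ nor $\dd\log M_{11}$ depends on the choices. Take logarithmic derivatives, using Cauchy's estimate for the error, and sum over $l$ with coefficients $-N_{jl}$. This gives \eqref{eq:expansion}.

At a Fuchsian point, $\rho(\delta)$ is the image under $\iota$ of the product of a lower unipotent, a diagonal and an upper unipotent matrix. Both unipotent factors are non-trivial, since $\gamma$ and $\delta$ have no common fixed point. Hence $M_{12}M_{21}\neq0$ there.
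\end{proof}

The next proof passes from Dehn twists to twist flows, as in the work of Goldman--Xia \cite{GX} on compact groups.

\begin{lemma}\label{lem:span}
On an open dense subset of $\QH^\circ$, the cotangent space is spanned by the forms $\dd\mu_{\gamma,j}$, where $\gamma$ ranges over the non-separating simple closed curves and $j$ over all indices.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the variety of good characters of $\Gamma$ in $\widetilde G$. It is irreducible \cite{Li} and carries Goldman's symplectic form. Let $\mathcal D$ be the distribution spanned by the Hamiltonian vector fields of the functions $\tr_{V_l}\rho(\gamma)$, for $\gamma$ non-separating and simple. It is invariant under the mapping class group. Let $n$ be its maximal rank, and let $\mathcal Y'$ be the invariant Zariski open set where this rank is attained. It suffices to prove that $n=\dim\mathcal Y$.

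\smallskip
\noindent\emph{Step 1: $\mathcal D$ is integrable.}
Fix $\gamma$, and let $\Gamma'$, $c_+$ and $\eta$ be as before. Consider the dense Zariski open subset of $\mathcal Y$ where $\rho|_{\Gamma'}$ is good and $\rho(c_+)$ is regular semisimple. On a finite \'etale cover $\mathcal Y_\gamma$ of it, we can conjugate $\rho(c_+)$ to a well-defined element $\lambda$ of the maximal torus $\widetilde T$. The map $\lambda$ is dominant on each component, as the families $\mathcal F(a)$ show.

An element $u\in\widetilde T$ acts algebraically on $\mathcal Y_\gamma$, by replacing $\rho(\eta)$ with $\rho(\eta)u$. By \cite{Go86}, the tangent spaces to the orbits are spanned by the Hamiltonian vector fields of the functions $\tr_{V_l}\rho(\gamma)$. The powers of the Dehn twist along $\gamma$ are the maps $p\mapsto\lambda(p)^m\cdot p$.

Let $p$ lie over $\mathcal Y'$. The differential at $p$ of such a power differs from the differential of the fixed element $u=\lambda(p)^m$ by a term tangent to the orbit. Hence
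\begin{equation}\label{eq:invariance}
u_*\mathcal D_p\subset\mathcal D_{u\cdot p}
\end{equation}
for all $u=\lambda(p)^m$. For a dense set of points $p$, these elements are Zariski dense in $\widetilde T$. So \eqref{eq:invariance} holds whenever $p$ and $u\cdot p$ lie over $\mathcal Y'$. Thus $\mathcal D$ is generically spanned by vector fields whose flows preserve it, and it is integrable.

\smallskip
\noindent\emph{Step 2: the leaves are open.}
Choose curves $\gamma_1,\dots,\gamma_k$ whose torus orbits span $\mathcal D$ at a general point $p$. Applying their actions one after the other gives a germ of an algebraic map $(\widetilde T^k,1)\to(\mathcal Y,p)$. It is a submersion onto the germ of the leaf through $p$. So the general leaf is contained in a subvariety of dimension $n$.

A foliation of positive codimension with this property has a non-constant rational first integral. This is a standard consequence of the countability of the set of components of the Chow variety; see \cite{GM}. If $n<\dim\mathcal Y$, we therefore obtain a non-constant rational function invariant under all the torus actions. It is invariant under the Dehn twists along non-separating curves, hence under the mapping class group.

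By Pickrell--Xia \cite{PX}, the mapping class group acts ergodically on each component of the character variety of a compact connected group. So our function is almost everywhere constant on the characters of the compact form of $\widetilde G$. The good ones among these form a totally real submanifold of maximal dimension in $\mathcal Y$. The function is therefore constant, a contradiction.
\end{proof}

\section{A boundary lemma}

Let $\Omega$, $i$ and $S$ be as in Theorem~\ref{thm:schur}. The following argument is an infinitesimal variant of the one used by Remmert--Stein \cite{RS} for proper holomorphic maps defined on products.

\begin{lemma}\label{lem:boundary}
For every non-separating simple closed curve $\gamma$, we have
\[
\dd\mu_{\gamma,i}\wedge S^*\dd\mu_{\gamma,i}=0\qquad\text{on }\QH^\circ.
\]
\end{lemma}

\begin{proof}
At every point of $\Omega$, the element $\rho(\gamma)$ has a unique eigenvalue of maximal modulus on $V_i$, and it is simple. Let $z_1,\dots,z_k$ be the quotients of the other eigenvalues by this one. They lie in the unit disc. For $|\zeta|<1$, the symmetric expression
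\[
\Phi_\zeta=\prod_{l=1}^k\frac{z_l-\zeta}{1-\bar\zeta z_l}
\]
is a holomorphic map from $\Omega$ to the unit disc.

We work on the set $\{|z|<1\}$ of Theorem~\ref{thm:faces}. There one of the $z_l$ equals $z$, and the others have modulus at most $c$. Let $p$ be a point with $|z(p)|>(1+c)/2$, and take $\zeta=z(p)$. One factor of $\Phi_\zeta$ vanishes at $p$, with differential $\dd z/(1-|\zeta|^2)$. The other factors have modulus at least $(1-c)/4$ at $p$. The Schwarz lemma gives $|\dd\Phi_\zeta(v)|\le\norm v_\Omega$ for $v\in T_p\Omega$, and so
\begin{equation}\label{eq:schwarz}
|\dd z(v)|\le C_1(1-|z|^2)\norm v_\Omega ,
\end{equation}
with $C_1$ independent of $p$.

Each ball $\{z\}\times\mathbb B$ with $|z|<1$ lies in $\Omega$. Hence, for fixed $w$, the norms $\norm{\partial/\partial w_l}_\Omega$ are bounded independently of $z$. Since $S$ is bounded, \eqref{eq:schwarz} shows that the holomorphic function
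\[
z\longmapsto\dd z\bigl(S\,\partial/\partial w_l\bigr)
\]
tends to zero along an arc of the unit circle. By Schwarz reflection, it vanishes identically. Thus $\dd z\wedge S^*\dd z=0$ on $\{|z|<1\}$. The identity extends to the connected manifold $\QH^\circ$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:schur}]
All curves in this proof are non-separating and simple. Call an index $j$ \emph{adapted} if, for every curve $\gamma$, the form $\dd\mu_{\gamma,j}$ lies at each point in an eigenspace of $S^*$. The index $i$ is adapted by Lemma~\ref{lem:boundary}. No form $\dd\mu_{\gamma,j}$ vanishes identically, by Theorem~\ref{thm:faces}. So, for adapted $j$, there are meromorphic functions $f_{\gamma,j}$ with
\[
S^*\dd\mu_{\gamma,j}=f_{\gamma,j}\,\dd\mu_{\gamma,j}.
\]

Let $j$ be adapted, let $\gamma,\delta$ be as in Lemma~\ref{lem:expansion}, and let $p$ be a point where $\dd\mu_{\gamma,j}\neq0$. By \eqref{eq:expansion}, the covectors $m^{-1}\dd\log\mu_{\gamma^m\delta,j}$ converge at $p$ to $\dd\log\mu_{\gamma,j}$. The eigenspaces of $S_p^*$ are finitely many closed subspaces, meeting only at zero. For large $m$, these covectors thus lie in the same eigenspace as their limit. In other words,
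\begin{equation}\label{eq:kill}
\dd\mu_{\gamma,j}(v)=\dd\mu_{\gamma^m\delta,j}(v)=0
\qquad\text{for }v\in\operatorname{im}\bigl(S_p-f_{\gamma,j}(p)\bigr)\text{ and large }m.
\end{equation}

\smallskip
\noindent\emph{Step 1: the eigenvalue does not depend on the root.}
Let $j$ be adapted and let $l$ be adjacent to $j$ in the Dynkin diagram. Given $\gamma$, choose $\delta$ as above. Consider the open set where
\[
|\mu_{\gamma,l}|>|\mu_{\gamma,l'}|\ \text{ for all }l'\neq l,\qquad b_l\neq0,\qquad \dd\mu_{\gamma,j}\neq0 .
\]
It is non-empty by Theorem~\ref{thm:faces}, applied to $\alpha_l$. At a point of this set, choose $r$ with $r^2<|\mu_{\gamma,l}|<r$, and evaluate \eqref{eq:expansion} on a vector $v$ as in \eqref{eq:kill}. We get
\[
0=\xi_j(v)-N_{jl}\,b_l\,m\,\mu_{\gamma,l}^m\,\dd\log\mu_{\gamma,l}(v)+O(|\mu_{\gamma,l}|^m).
\]
Letting $m\to\infty$ gives $\xi_j(v)=0$. Dividing by $m\mu_{\gamma,l}^m$ and letting $m\to\infty$ again gives $\dd\mu_{\gamma,l}(v)=0$, because $N_{jl}b_l\neq0$.

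Hence $S^*\dd\mu_{\gamma,l}=f_{\gamma,j}\,\dd\mu_{\gamma,l}$ on an open set, and so everywhere. The Dynkin diagram is connected. It follows that all indices are adapted, and that $f_{\gamma,j}=f_\gamma$ is independent of $j$.

\smallskip
\noindent\emph{Step 2: the eigenvalue does not depend on the curve.}
Let $\gamma$ and $\delta$ cross once. Let $p$ be a point where no $\dd\mu_{\gamma,j}$ vanishes, and let $v\in\operatorname{im}(S_p-f_\gamma(p))$. Lift the representations locally to $\widetilde G$. By \eqref{eq:kill}, all eigenvalues of $\rho(\gamma)$ on $V_l$ have zero derivative along $v$. So do those of $\rho(\gamma^m\delta)$ for large $m$.

By the Cayley--Hamilton theorem, the sequence $\tr_{V_l}\rho(\gamma^m\delta)$ satisfies the linear recurrence given by the characteristic polynomial of $\rho(\gamma)$. The coefficients have zero derivative along $v$, so the derivatives of the traces satisfy the same recurrence. They vanish for large $m$, and the recurrence can be run backwards because $\rho(\gamma)$ is invertible. Hence they vanish for $m=0$.

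The fundamental characters are local coordinates on $\widetilde T$ at regular elements. We conclude that $\dd\mu_{\delta,j}(v)=0$ for all $j$, and therefore $f_\delta=f_\gamma$. This applies to both orientations of $\delta$. Any two non-separating curves are joined by a chain in which consecutive curves cross once \cite[Chapter 4]{FM}. So all the $f_\gamma$ are equal to a single function $f$.

\smallskip
\noindent\emph{Step 3: conclusion.}
By Lemma~\ref{lem:span}, $S$ is multiplication by $f$ on an open dense set. By continuity it is scalar everywhere. At a Fuchsian point, the tangent space of $\QH^\circ$ is the complexification of that of $\Hit$. The complexification of an almost complex structure has both eigenvalues $\pm\ii$, so it is not scalar. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Omega=M_1\times M_2$. Each point $p=(p_1,p_2)$ of $\QH^\circ$ is smooth, so $M_1$ and $M_2$ are smooth at $p_1$ and $p_2$. Let $S$ be the projection onto $TM_1$ along $TM_2$. It is holomorphic on $\QH^\circ$. At $p$, it is the differential of the holomorphic self-map $(p_1',p_2')\mapsto(p_1',p_2)$ of $\Omega$. Hence $\norm{Sv}_\Omega\le\norm v_\Omega$.

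By Theorem~\ref{thm:schur}, $S$ is scalar, so it is zero or the identity. One of the two factors then has an isolated point. Since $\Omega$ is connected, that factor is a point.
\end{proof}

\begin{remark}
The proof uses the boundary of $\QH$ and its complex structure. It does not decide whether smaller domains, such as the fully hyperconvex locus of \cite{FPV}, are products. It also leaves open whether $\QH$ is homeomorphic to $\Hit\times\Hit$.
\end{remark}

\begin{thebibliography}{GGKW}

\bibitem[BZ]{BZ} A. Berenstein and A. Zelevinsky, \emph{Tensor product multiplicities, canonical bases and totally positive varieties}, Invent. Math. 143 (2001).

\bibitem[Be]{Bers} L. Bers, \emph{Simultaneous uniformization}, Bull. Amer. Math. Soc. 66 (1960).

\bibitem[BPS]{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

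\bibitem[BCL]{BCL} M. Bridgeman, R. Canary and F. Labourie, \emph{Simple length rigidity for Hitchin representations}, Adv. Math. 360 (2020).

\bibitem[CTW]{CTW} B. Collier, J. Toulisse and R. Wentworth, \emph{Higgs bundles, isomonodromic deformations and minimal surfaces}, preprint.

\bibitem[DS]{DS} D. Dumas and A. Sanders, \emph{Uniformization of compact complex manifolds by Anosov homomorphisms}, Geom. Funct. Anal. 31 (2021).

\bibitem[ES1]{ES1} C. El Emam and N. Sagman, \emph{Complex affine spheres and a Bers theorem for $\SL(3,\C)$}, arXiv:2406.15287.

\bibitem[ES2]{ES2} C. El Emam and N. Sagman, \emph{Complex harmonic maps and rank 2 higher Teichm\"uller theory}, arXiv:2506.11746.

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FPV]{FPV} J. Farre, B. Pozzetti and G. Viaggi, \emph{Geometry of hyperconvex representations of surface groups}, arXiv:2407.20071.

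\bibitem[FG]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[Go1]{Go84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Go2]{Go86} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[GX]{GX} W. Goldman and E. Xia, \emph{Ergodicity of mapping class group actions on $\mathrm{SU}(2)$-character varieties}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011.

\bibitem[GM]{GM} X. G\'omez-Mont, \emph{Integrals for holomorphic foliations with singularities having all leaves compact}, Ann. Inst. Fourier 39 (1989).

\bibitem[GGKW]{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).

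\bibitem[KLP]{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. 22 (2018).

\bibitem[KW]{KW} I. Kim and X. Wan, \emph{K\"ahler metrics on the space of convex real projective structures compatible with the Goldman symplectic form}, arXiv:2612.04081.

\bibitem[Ko1]{Ko59} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).

\bibitem[Ko2]{Ko79} B. Kostant, \emph{The solution to a generalized Toda lattice and representation theory}, Adv. Math. 34 (1979).

\bibitem[La]{La} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[Li]{Li} J. Li, \emph{The space of surface group representations}, Manuscripta Math. 78 (1993).

\bibitem[Mc]{Mc} C. McMullen, \emph{Hausdorff dimension and conformal dynamics I: Strong convergence of Kleinian groups}, J. Differential Geom. 51 (1999).

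\bibitem[PX]{PX} D. Pickrell and E. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces}, Comment. Math. Helv. 77 (2002).

\bibitem[RS]{RS} R. Remmert and K. Stein, \emph{Eigentliche holomorphe Abbildungen}, Math. Z. 73 (1960).

\bibitem[RT1]{RT1} N. Rungi and A. Tamburelli, \emph{Pseudo-K\"ahler structure on the $\SL(3,\R)$-Hitchin component and Goldman symplectic form}, arXiv:2306.02699.

\bibitem[RT2]{RT2} N. Rungi and A. Tamburelli, \emph{Complex Lagrangian minimal surfaces, bi-complex Higgs bundles and $\SL(3,\C)$-quasi-Fuchsian representations}, preprint, 2024.

\bibitem[Ta]{Ta} A. Tamburelli, \emph{Global comparison of pseudo-K\"ahler structures on the $\SL(3,\R)$-Hitchin component}, arXiv:2607.20334.

\bibitem[We]{We} T. Weisman, \emph{An extended definition of Anosov representation for relatively hyperbolic groups}, arXiv:2205.07183.

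\end{thebibliography}

\end{document}
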